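\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\title{\large Kato's Inequality and the Global Minimality\\ of Magnetic Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The symmetric vortex of degree one is shown to be the unique minimizer of the
magnetic Ginzburg--Landau energy on $\R^2$ in its topological class, for every
value of the coupling constant $\lambda$. For $\lambda<1$ the same is shown in
every degree. This proves the symmetry of minimizers conjectured by Jaffe and
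Taubes in these cases, and determines all couplings and degrees for which the
symmetric vortex has least energy.
\end{abstract}

\section{Introduction}

Consider the magnetic Ginzburg--Landau, or abelian Higgs, energy
\begin{equation}\label{E}
E(u,A):=\frac12\int_{\R^2}\Big[|\nabla^Au|^2+B^2+\frac\lambda4(1-|u|^2)^2\Big]dx
\end{equation}
with coupling constant $\lambda>0$, where $\nabla^A=\nabla-iA$ and
$B=\curl A$. By a {\it configuration} we mean a pair
$u\in L^2_{\rm loc}(\R^2;\mathbb C)$, $A\in L^2_{\rm loc}(\R^2;\R^2)$ of finite
energy. Its {\it degree}
\begin{equation}\label{deg}
\deg(u,A):=\frac1{2\pi}\int_{\R^2}\mu\,dx,\qquad
\mu:=2\Im\big(\overline{\nabla^A_1u}\,\nabla^A_2u\big)+(1-|u|^2)B,
\end{equation}
is an integer, the winding number of $u$ at infinity (\cite{Ai01}; see
Lemma~\ref{approx}). Two configurations are {\it equivalent} if they differ by a
translation and a gauge transformation
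$(u,A)\mapsto(e^{i\chi}u,A+\nabla\chi)$, $\chi\in H^1_{\rm loc}$. Since
$(u,A)\mapsto(\bar u,-A)$ reverses the degree, we only consider degrees $n\ge1$.

In polar coordinates, the {\it symmetric} configurations of degree $n$ are
\begin{equation}\label{sym}
u=f(r)e^{in\theta},\qquad A=(n-\beta(r))\,d\theta,\qquad f\ge0,\quad\beta(0)=n.
\end{equation}
Let $E_n$ be the infimum of their energies. It is attained \cite{P80, BeC89}, and
a configuration \eqref{sym} attaining it is called an {\it $n$-vortex}.

Our purpose is to decide when the $n$-vortex minimizes $E$ among {\it all}
configurations of degree $n$. The question belongs to the conjectures of Jaffe and
Taubes \cite{JT80} (see also \cite{R02}). The expected answer is that it does so for
$n=1$ and every $\lambda$, and for every $n$ in the attractive case $\lambda<1$.

\begin{thm}[Repulsive case]\label{T1}
Let $\lambda>1$. Every configuration of degree $n\ge1$ satisfies
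\begin{equation}\label{main1}
E(u,A)\ge E_1+\pi(n-1).
\end{equation}
The $1$-vortex is unique, and every configuration of degree one with energy $E_1$
is equivalent to it.
\end{thm}

\begin{thm}[Attractive case]\label{T2}
Let $0<\lambda<1$ and $n\ge1$. Every configuration of degree $n$ satisfies
$E(u,A)\ge E_n$. The $n$-vortex is unique, and equality holds only for
configurations equivalent to it.
\end{thm}

Together with known results for the other parameters, this gives a complete
answer.

\begin{thm}\label{T3}
The $n$-vortex minimizes $E$ among the configurations of degree $n$ if and only
if $n=1$ or $\lambda\le1$.
\end{thm}

The proofs start from the idea behind Kato's inequality \cite{K72}, which
Hiroshima, Ichinose and L\H{o}rinczi \cite{HILo17} carried over to relativistic
operators: a magnetic operator acting on $u$ is compared with a scalar operator
acting on $|u|$. Only the local form of the inequality is needed here. By itself
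this comparison forgets the degree, so we keep what it discards. With the current
$J:=\Im(\bar u\nabla^Au)$, one has, where $u\ne0$,
\begin{equation}\label{kato}
\Re\big[(\sgn u)(-i\nabla-A)^2u\big]=-\Delta|u|+\frac{|J|^2}{|u|^3},\qquad
|\nabla^Au|^2=\big|\nabla|u|\big|^2+\frac{|J|^2}{|u|^2},
\end{equation}
with $\sgn u=\bar u/|u|$. In both theorems we build from $|u|$ a symmetric
configuration with which to compare $(u,A)$.

For $\lambda<1$ we bound the remainder in \eqref{kato} on each level curve of
$|u|$ by the enclosed flux, and rearrange. This step is taken from Erd\H{o}s's
proof of the magnetic Faber--Krahn inequality \cite{E96}. It leads to a functional
smaller than the symmetric energy, and we show that the two have the same minimum.

For $\lambda>1$ rearrangement loses too much. We divide a solution $u$ by a
symmetric function centered at one of its zeros and apply a Pohozaev identity to
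the quotient. This is the device of Mironescu \cite{M96} for the problem without
magnetic field; the corresponding splitting of the energy goes back to \cite{LM99}.
If one divides by the vortex itself, the magnetic field produces a term without a
sign. The new point is to remove this term by coupling the radial Maxwell equation
to the circular means of $|u|^2$ (Lemma~\ref{adapt}). All the information on $u$
that is then needed to control the coefficients is the bound $|u|\le1$ given by
Kato's inequality.

We recall what was known. For $\lambda=1$, Bogomol'nyi \cite{Bo76} showed that
$E\ge\pi n$, and Taubes \cite{T80, JT80} found all cases of equality. Modulo gauge
they are parametrized by the $n$ zeros of $u$, and coinciding zeros give the
$n$-vortex. In particular $E_n=\pi n$ for $\lambda=1$. Gustafson and Sigal
\cite{GS00} proved the local form of the conjectures: the $1$-vortex is linearly
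stable for all $\lambda$, while for $n\ge2$ the $n$-vortex is stable if $\lambda<1$
and the Hessian of $E$ has a negative direction if $\lambda>1$. Rivi\`ere \cite{R02}
(see also \cite{PR00}) treated the global problem for sufficiently large $\lambda$
by asymptotic analysis. Uniqueness within the class \eqref{sym} was shown in
\cite{ABG99} for $\lambda\ge4n^2$. To our knowledge, global minimality has remained
open away from the self-dual and the asymptotic regimes.

Section 2 collects lemmas on the degree, on radial comparison functions and on
rearrangement. The theorems are proved in Section 3, and Section 4 says what is left
open. Appendix A contains the fixed point argument for Lemma~\ref{adapt}.

\section{Technical Lemmas}

We write $D_L$ for the disc of radius $L$ about the origin, $\tau$ for the unit
tangent of a boundary curve, and $\varepsilon$ for the expression in brackets in
\eqref{E}. Direct calculation gives $\mu=B+\curl J$ and Bogomol'nyi's identity
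\begin{equation}\label{bog}
\varepsilon-\mu=|(\nabla^A_1+i\nabla^A_2)u|^2+\Big(B-\frac{1-|u|^2}2\Big)^2
+\frac{\lambda-1}4(1-|u|^2)^2 .
\end{equation}
A {\it solution} is a configuration satisfying the Euler--Lagrange equations
\begin{equation}\label{GL}
(-i\nabla-A)^2u=\frac\lambda2(1-|u|^2)u,\qquad J=(\partial_2B,-\partial_1B).
\end{equation}

\subsection{Kato's inequality and the degree}

\begin{lemma}\label{reg}
Let $(u,A)$ be a solution on $\R^2$, or in a Hermitian line bundle over a flat
square torus of side at least $4$. Then it is smooth in a suitable gauge, and
$|u|\le1$. The derivatives of $B$ and the covariant derivatives of $u$ of any order
$k\ge0$ are bounded in terms of $k$, $\lambda$ and an upper bound for the energy.
On $\R^2$, $|u(x)|\to1$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
On each unit disc there is a Coulomb gauge with $\|A\|_{H^1}\le C\|B\|_{L^2}$. In
this gauge \eqref{GL} is an elliptic system, and the usual bootstrap gives
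smoothness and the bounds (cf. \cite{JT80}). Kato's inequality \cite{K72} gives
$-\Delta|u|\le\frac\lambda2(1-|u|^2)|u|$ in the sense of distributions. On the
torus, $|u|\le1$ follows by looking at a maximum point. On $\R^2$ the function
$(|u|-1)_+$ is subharmonic and in $L^2$, hence zero. Finally, $1-|u|^2$ is
Lipschitz and in $L^2$, so it tends to zero.
\end{proof}

Call a configuration {\it elementary} if it is smooth, $|u|\le1$, and it equals
$(e^{in\theta},n\,d\theta)$ outside some disc.

\begin{lemma}\label{approx}
The degree of a configuration $(u,A)$, taken in a gauge with
$A\in H^1_{\rm loc}$, is the winding number of $u$ on $\partial D_L$ along a
sequence $L\to\infty$. For each $\delta>0$ there is an elementary configuration of
the same degree with energy at most $E(u,A)+\delta$.
\end{lemma}

\begin{proof}
The Coulomb gauge has $A\in H^1_{\rm loc}$, and then $u\in H^1_{\rm loc}$. Choose
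$L\to\infty$ such that $u\in H^1(\partial D_L)$, Stokes' formula holds on $D_L$,
and $L\int_{\partial D_L}\varepsilon\to0$. Since $|\nabla|u||\le|\nabla^Au|$, we
have $|u|\to1$ uniformly on these circles. By the Schwarz inequality,
$\int_{\partial D_L}|J|\to0$. Write $u=\rho(\theta)e^{i\varphi(\theta)}$ on
$\partial D_L$. Then
$$
\varphi(2\pi)-\varphi(0)=\int_{D_L}B+\int_{\partial D_L}\frac{J\cdot\tau}{|u|^2}
=\int_{D_L}\mu+o(1),
$$
which is the first assertion.

Put $p(\theta)=\varphi'(\theta)-LA\cdot\tau$ and $\chi(r)=(L+1-r)_+$. For $r>L$
replace $(u,A)$ by
$$
\big((1-\chi(1-\rho))e^{i\varphi},\ (\varphi'-\chi p)\,d\theta\big).
$$
The traces of $u$ and $A\cdot\tau$ match on $\partial D_L$, and the new energy
outside $D_L$ is at most $C\int_{\partial D_L}\varepsilon$. Replacing $u$ by
$u/\max(1,|u|)$ does not increase the energy. After a gauge transformation the pair
equals $(e^{in\theta},n\,d\theta)$ for $r>L+1$. Finally mollify it, and join the
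mollified pair to the original one by a smooth convex combination in $L+2<r<L+3$.
As $u$ is bounded, the energies converge when the mollification is removed.
\end{proof}

\subsection{Radial comparison functions}

From now on $t=\log r$, a dot denotes $\partial_t=r\partial_r$, and a prime denotes
$\partial_r$. For a positive function $f$ we put
$$
F:=f^2,\qquad y:=\dot f/f .
$$
The first equation of \eqref{GL} for a symmetric configuration is
\begin{equation}\label{feq}
\ddot f=\Big[\beta^2-\frac\lambda2r^2(1-f^2)\Big]f,\quad\text{that is,}\quad
\dot y=\beta^2-y^2-\frac\lambda2r^2(1-F).
\end{equation}
A {\it supersolution} satisfies the first relation in \eqref{feq} with $\le$.

\begin{lemma}\label{comp}
Let $\beta\ge0$ be continuous and nonincreasing, with $\beta=n+O(r)$ as $r\to0$.
Let $f$ solve \eqref{feq}, with $0<f\le1$ and $f\to1$ as $r\to\infty$.

{\rm(i)} As $r\to0$, $f/r^n$ has a positive limit and $y\to n$.

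{\rm(ii)} Let $g$ be a supersolution with $0<g\le1$, $g\to1$ as $r\to\infty$ and
$\dot g\to0$ as $r\to0$. Then $f\le g$.

{\rm(iii)} $0\le y\le n$.
\end{lemma}

\begin{proof}
(i) The bracket in \eqref{feq} is $n^2+O(e^t)$ as $t\to-\infty$. Regarded as a
linear equation, \eqref{feq} therefore has solutions asymptotic to $e^{\pm nt}$,
together with their derivatives. Now use that $f$ is bounded.

(ii) The function $v=\log(f/g)$ satisfies
$\partial_t(fg\dot v)\ge\frac\lambda2r^2fg(f^2-g^2)$, so $fg\dot v$ increases while
$v>0$. Suppose $v(t_0)>0$. If $\dot v(t_0)\ge0$, then $v$ increases on
$[t_0,\infty)$, although $v\to0$. If $\dot v(t_0)<0$, then $fg\dot v$ stays below a
negative constant on $(-\infty,t_0]$, although $fg\dot v=g\dot f-f\dot g\to0$.

(iii) For $k>1$, $f(kr)$ is a supersolution, so $f$ is nondecreasing by (ii). The
upper bound follows from $\dot y\le n^2-y^2$ and (i).
\end{proof}

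A {\it monotone profile} is a pair $(f,\beta)$ such that \eqref{sym} is a solution,
$0<f\le1$, and $\beta$ is positive and nonincreasing. Its magnetic field $h$
satisfies
$$
\dot\beta=-r^2h,\qquad\dot h=-F\beta .
$$
Finite energy implies that $\beta=n+O(r)$ at the origin and that $h\to0$ at
infinity.

\begin{lemma}\label{uniq}
For each $n$ and $\lambda$ there is at most one monotone profile.
\end{lemma}

\begin{proof}
Let $(f_1,\beta_1)$ and $(f_2,\beta_2)$ be two of them. For $k\ge1$ put
$m(k)=\sup_rf_2(r)/f_1(kr)$. By Lemma~\ref{comp}, $m$ is finite, continuous and
nonincreasing. Suppose that $m(k)\le k$. Then
$W=\beta_1(kr)h_2(r)-k^2\beta_2(r)h_1(kr)$ satisfies
$$
\dot W=\beta_1(kr)\beta_2(r)\big[k^2f_1(kr)^2-f_2(r)^2\big]\ge0
$$
and tends to zero at infinity. So $W\le0$. Since
$\partial_t\big(\beta_1(kr)/\beta_2(r)\big)=r^2W/\beta_2^2$, we get
$\beta_1(kr)\le\beta_2(r)$. Hence $f_1(kr)$ is a supersolution of the equation for
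$f_2$, and $m(k)\le1$.

If $m(1)>1$, there would be a $k>1$ with $m(k)=k$, which we have just excluded.
So $m(1)\le1$, which gives $f_2\le f_1$ and $\beta_1\le\beta_2$. Exchanging the two
profiles ends the proof.
\end{proof}

The next lemma provides the comparison functions for Theorem~\ref{T1}. It will be
used with $R(r)$ equal to the mean of $|u|^2$ over $\partial D_r$. The proof is in
Appendix A.

\begin{lemma}\label{adapt}
Let $R$ be continuous on $[0,\infty)$, with $0\le R\le\min(1,Cr^2)$ for some $C$.
There are $f,\beta,\eta$ and a bounded function $h$ such that \eqref{feq} holds and
\begin{equation}\label{ad}
\dot\eta=-F\beta,\qquad\dot\beta=-r^2h,\qquad
h=\eta+\Big(\eta-\frac12\Big)_+\Big(\frac RF-1\Big).
\end{equation}
Moreover $r^2/(r^2+8/\lambda)\le F\le1$. The functions $\beta,\eta$ are continuous
on $[0,\infty)$, positive, and decrease to zero, and $\beta(0)=1$.
\end{lemma}

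Define $r_1=e^{t_1}\ge0$ by $\{r>0:\eta>\frac12\}=(0,r_1)$. For $r<r_1$ put
\begin{equation}\label{Z}
Z:=\frac{\eta-\frac12}\beta,\qquad\zeta:=\frac ZF,\qquad
\xi:=\frac{r^2h}\beta=\frac{r^2}{2\beta}+r^2\zeta R,
\end{equation}
so that $\dot Z=-F+\xi Z$.

\begin{lemma}\label{est}
Let $\lambda\ge1$. The functions of Lemma~\ref{adapt} have the following properties.

{\rm(i)} The pair $(fe^{i\theta},(1-\beta)d\theta)$ has finite energy.

{\rm(ii)} For $r>r_1$ we have $0\le1-2\eta\le F$. In particular, $\eta(0)=\frac12$
if $r_1=0$.

{\rm(iii)} For $r<r_1$ the functions
$$
\alpha_1:=2-\xi\zeta+4y\zeta,\qquad
\alpha_2:=r^2\big[2-\xi\zeta-2(1-y)\zeta\big]
$$
satisfy $\alpha_1>0$ and $\alpha_1+\alpha_2>0$.
\end{lemma}

\begin{proof}
Lemma~\ref{comp} applies with $n=1$, so $0\le y\le1$.

(i) We have $\int\dot f^2dt\le\int\dot f\,dt=1$ and $1-F\le8/(\lambda r^2)$. The
other two terms are finite because $-\partial_t(\beta\eta)=F\beta^2+r^2h\eta$,
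where $h$ is bounded and equals $\eta$ for $r>r_1$.

(ii) For $r>r_1$ the function $\sigma=2\eta-1+F$ satisfies
$$
\dot\sigma=2F(y-\beta),\qquad
\partial_t(y-\beta)+(y+\beta)(y-\beta)\le\tfrac12r^2\sigma ,
$$
where $\lambda\ge1$ was used. So $\sigma$ has no negative local minimum. It tends to
zero at infinity. Hence it suffices to show that $\sigma\ge0$ at $r=r_1$. This is
clear if $r_1>0$. Suppose that $r_1=0$ and $\sigma(0)<0$. Then
$(y-\beta)\exp\int_0^t(y+\beta)$ tends to zero as $t\to-\infty$ and is strictly
decreasing there. So $\sigma$ decreases near the origin, and it would have a negative
minimum.

(iii) The proof has three steps.

{\it Bound for $r_1$.} For $r>r_1$ we have
$(\beta-r\eta)'=F\beta-r\eta-\eta\le\beta-r\eta$. If $\beta-r\eta$ were negative
somewhere, it would tend to $-\infty$ exponentially, which is impossible since
$\eta\le\frac12$. So $\beta(r_1)\ge r_1/2$. On $(0,r_1)$ we have $h\ge\frac12$, so
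$\beta(r_1)\le1-r_1^2/4$. Hence $r_1\le\sqrt5-1$. Using $R\le1$ in \eqref{Z}, we
obtain
\begin{equation}\label{r1}
r_1^2<\frac{14}9,\qquad\xi\le\frac{r^2}{r_1}+r^2\zeta .
\end{equation}

{\it Growth of $F$.} Regarding $F$ and $y$ as functions of $t$, we claim that
\begin{equation}\label{growth}
F(t')\le(1+y(t))\,e^{2y(t)(t'-t)}F(t)\qquad(t'\ge t).
\end{equation}
Put $G=F(1+y)$. If $G(t)\ge1$, the claim follows from $F\le1$. Otherwise let
$(t_-,t_+)$ be the component of $\{G<1\}$ that contains $t$. There, by \eqref{feq},
$$
\partial_t(F\dot y)=F\big[2\beta\dot\beta-\lambda r^2(1-G)\big]\le0 .
$$
If $t_-$ is finite, then $F\dot y\le\dot G\le0$ at $t_-$. If $t_-=-\infty$, then
$F\dot y\to0$ there. So $y$ is nonincreasing on $(t_-,t_+)$, which gives
$F(t')\le e^{2y(t)(t'-t)}F(t)$ for $t'\le t_+$. For $t'>t_+$ we use
$F(t')\le1=(1+y(t_+))F(t_+)$. This proves \eqref{growth}. It also shows that $y>0$,
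since otherwise $f=1$ on a half-line, contrary to \eqref{feq} and $\beta>0$.

{\it Conclusion.} Fix $r<r_1$, and write $s=r/r_1=e^{-L}$ and $y=y(t)$. Since
$\beta$ decreases, $\zeta\le\int_t^{t_1}F(t')F(t)^{-1}dt'$. From $\dot F\le2F$ and
from \eqref{growth} we get, respectively,
\begin{equation}\label{zeta}
2s^2\zeta\le1,\qquad
\zeta\le(1+y)\frac{e^{2yL}-1}{2y}\le(1+y)Le^{2yL}.
\end{equation}
Put $X=2y\zeta/(1+y)$ and $p=1+1/y\ge2$. By \eqref{zeta}, $s^2(1+X)^p\le1+X$.
On the other hand,
$$
(1+X)^p\ge pX+\tfrac12p(p-1)X^2=2\zeta+\frac{2\zeta^2}{1+y}.
$$
Therefore $s^2(\zeta+\zeta^2)\le\frac{1+y}2+y\zeta$. Since $ze^{-z}\le\frac25$ for
$z\ge0$, \eqref{zeta} also gives
$$
\frac{1+y}2+2(1-y)s^2\zeta\le\frac{1+y}2+\min\Big\{1-y,\ \frac25(1+y)\Big\}\le\frac97 ;
$$
the maximum of the middle member is at $y=\frac37$. With \eqref{r1} we find
$$
\xi\zeta+2(1-y)r^2\zeta<\frac{14}9\Big(\frac97+y\zeta\Big)\le2+\frac{4y\zeta}{1+r^2},
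$$
because $\frac{14}9\cdot\frac{23}9<4$. Multiplying by $1+r^2$, we see that
$\alpha_1+\alpha_2>0$. As $\alpha_2\le r^2\alpha_1$, also $\alpha_1>0$.
\end{proof}

\subsection{Rearrangement and a relaxed energy}

Put $K(X,Y):=(X-Y)_+^2+2XY$. Thus $K=X^2+Y^2$ for $X\ge Y$, and $K=2XY$ for
$X\le Y$. It is a $C^1$ function, convex in $X$, with $K_X=2\max(X,Y)$ and
$K_Y=2\min(X,Y)$. For $X>0$ and $Y\ge0$,
\begin{equation}\label{K}
\frac{K(X,Y)}X=\min_{\tilde X\ge X}\Big(\tilde X+\frac{Y^2}{\tilde X}\Big).
\end{equation}
Let ${\cal C}_n$ be the set of pairs $(f,\beta)$ of locally absolutely continuous
functions on $(0,\infty)$ with $0\le f\le1$, $f'\ge0$, $0\le\beta\le n$ and
$\beta(0)=n$. Values at $0$ are understood as limits. With $X=f'$ and
$Y=\beta f/r$, define
$$
{\cal R}(f,\beta):=\pi nf(0)^2+\pi\int_0^\infty
\Big[K(X,Y)+\frac{\beta'^2}{r^2}+\frac\lambda4(1-f^2)^2\Big]r\,dr .
$$
If $X\ge Y$ a.e. and $f(0)=0$, this is the energy of \eqref{sym}.

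\begin{lemma}\label{rearr}
Let $(u,A)$ be a smooth configuration of degree $n\ge1$ with $|u|\le1$ and
$|u|\to1$ at infinity. Then ${\cal R}(f,\beta)\le E(u,A)$ for some
$(f,\beta)\in{\cal C}_n$.
\end{lemma}

\begin{proof}
Let $\rho=|u|$, and let $1-f$ be the symmetric decreasing rearrangement of
$1-\rho\in H^1(\R^2)$. The potential energy is unchanged, and $f(0)=0$ because $u$
has a zero. Choose increasing sets $\Omega_r$ of area $\pi r^2$ with
$\{\rho<f(r)\}\subset\Omega_r\subset\{\rho\le f(r)\}$. Put
$$
\beta_0(r)=n-\frac1{2\pi}\int_{\Omega_r}B,\qquad\beta=\min(|\beta_0|,n).
$$
The Schwarz inequality on the sets $\Omega_{r'}\setminus\Omega_r$ shows that
$\beta_0$ is locally absolutely continuous and that
$2\pi\int\beta'^2r^{-1}dr\le\int B^2$.

For $0<s<1$ let $I(s)=\int_{\{\rho=s\}}|\nabla\rho|$. For a.e.\ $s$ there is exactly
one $r=r(s)$ with $f(r)=s$, and $f'(r)>0$. The P\'olya--Szeg\H{o} inequality for the
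truncations of $\rho$ gives
$\int_{s_1}^{s_2}I\,ds\ge\int_{s_1}^{s_2}2\pi rf'(r)\,ds$. Hence $I\ge2\pi rX$ for
a.e.\ $s$.

If $s$ is a regular value of $\rho$, then $\{\rho<s\}$ is a bounded smooth open set
containing all zeros of $u$. So $u$ winds $n$ times along its boundary, and
$$
\int_{\partial\{\rho<s\}}\frac{J\cdot\tau}{s^2}=2\pi n-\int_{\{\rho<s\}}B=2\pi\beta_0(r).
$$
By \eqref{kato}, the Schwarz inequality and \eqref{K}, we have for a.e.\ $s$
\begin{equation}\label{chain}
\int_{\{\rho=s\}}\frac{|\nabla^Au|^2}{|\nabla\rho|}
\ge I+\frac{(2\pi s\beta_0)^2}I\ge I+\frac{(2\pi rY)^2}I\ge2\pi r\,\frac{K(X,Y)}X .
\end{equation}
Integrate in $s$, and use the coarea formula, $ds=X\,dr$ and $K(0,Y)=0$. The result
is $\int|\nabla^Au|^2\ge2\pi\int K(X,Y)\,r\,dr$.
\end{proof}

\begin{lemma}\label{relax}
Let $0<\lambda<1$. Then $\min_{{\cal C}_n}{\cal R}=E_n$. Every minimizer is a
monotone profile, defines an $n$-vortex, and satisfies $X>Y$ a.e.
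\end{lemma}

\begin{proof}
By Lemmas~\ref{approx} and~\ref{rearr}, $\inf{\cal R}\le E_n$. Testing with the
$n$-vortex of coupling constant $1$ gives $E_n<\pi n$.

{\it Existence.} Since $K\ge X^2$, a minimizing sequence is bounded in
$H^1_{\rm loc}(0,\infty)$, and $|n-\beta|\le Cr$ uniformly. A subsequence converges
locally uniformly and weakly in $H^1_{\rm loc}$ to a pair in ${\cal C}_n$. The
integral over $[\delta,1/\delta]$ is lower semicontinuous by convexity in the
derivatives. Moreover $K\ge2XY$ gives
$$
nf(0)^2+\int_0^\delta K\,r\,dr\ge(n-C\delta)f(\delta)^2 .
$$
Letting $\delta\to0$, we see that the limit is a minimizer. No minimizer has constant
$f$, since then $f=1$ and ${\cal R}\ge\pi n$.

{\it First variation.} Let $(f,\beta)$ be a minimizer. Truncating $\beta$ to $[0,n]$
does not increase ${\cal R}$, so $\beta$ may be varied freely. Thus $h=-\beta'/r$
satisfies $h'=-f\min(X,Y)$, and $h$ decreases to zero at infinity.

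Let $P$ be a primitive of $\beta\min(X,Y)-\frac\lambda2rf(1-f^2)$, which is
integrable near $0$. Let $\phi$ be bounded with compact support in $(0,\infty)$, with
$\int\phi=0$ and $f'+\delta\phi\ge0$ for small $\delta>0$. Varying $f'$ by
$\delta\phi$ gives $\int(r\max(X,Y)-P)\phi\,dr\ge0$. So the constant in $P$ can be
chosen such that $P\le r\max(X,Y)$ a.e., with equality a.e.\ on $\{f'>0\}$. Put
$$
Q=P-\beta f,\qquad\Sigma=h-\frac\lambda2(1-f^2).
$$
Then $Q_+=r(X-Y)_+$ a.e., $Q\ge0$ a.e.\ on $\{f'>0\}$, $\Sigma\to0$ at infinity, and
\begin{equation}\label{QS}
Q'=-\frac\beta rQ_++rf\Sigma,\qquad\Sigma'=\frac frQ_+-(1-\lambda)ff'.
\end{equation}
If $f(r)>0$ for all $r>0$, then $Q(0)\ge0$. Indeed, when $f(0)=0$, the set
$\{f'>0\}$ has positive measure in every interval $(0,\delta)$. When $f(0)>0$, we may
vary $f$ by $-\delta\int_r^\infty\phi$ with any $\phi\ge0$, and obtain
$\int(Q_+-Q)\phi+Q(0)\int\phi\ge0$. Now take $\phi$ concentrated on $\{f'>0\}$.

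{\it Positivity of $Q$.} Suppose that $f(r_0)>0$ and $Q(r_0)\le0$ for some $r_0>0$.
If $\Sigma(r_0)\le0$, then \eqref{QS} and Gronwall's lemma give $Q_++\Sigma_+=0$ on
$[r_0,\infty)$. There $\Sigma$ is nonpositive, nonincreasing and tends to zero. So
it vanishes, and $f$ is constant there since $\lambda<1$. We have shown that
\begin{equation}\label{fw}
\Sigma(r_0)\le0\quad\Longrightarrow\quad\Sigma(r_0)=0\ \text{ and }\ f(r_0)=1 .
\end{equation}
In every case, then, $\Sigma(r_0)\ge0$. Gronwall's lemma in the backward direction
gives $Q_++(-\Sigma)_+=0$ on $(0,r_0]$. There $f'\le nf/r$, so $f>0$, and hence
$Q(0)\ge0$. Since $Q\le0$ and $Q'=rf\Sigma\ge0$, we get $Q=\Sigma=0$ on $(0,r_0]$.
By \eqref{QS} and \eqref{fw}, $f$ is identically $1$, a contradiction.

Thus $X>Y$ a.e.\ on $\{f>0\}$, while $X=Y=0$ a.e.\ on $\{f=0\}$. So $K=X^2+Y^2$, and
finiteness of ${\cal R}$ forces $f(0)=0$. Hence ${\cal R}(f,\beta)$ is the energy of
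\eqref{sym}. It is therefore at least $E_n$, and so equal to $E_n$. As a minimizer of
the symmetric energy, $(f,\beta)$ solves the radial equations. Uniqueness for their
initial value problems shows that the nonnegative functions $f$ and $\beta$ have no
zeros in $(0,\infty)$.
\end{proof}

\section{Proof of Theorems}

\subsection{Proof of Theorem 1.1}

Let $\lambda>1$. We work with the excess energy
$$
{\cal X}(u,A):=E(u,A)-\pi\deg(u,A)=\frac12\int(\varepsilon-\mu)\,dx,
$$
whose density is nonnegative by \eqref{bog}. The main step concerns solutions of any
degree.

\begin{prp}\label{key}
Let $(u,A)$ be a solution on $\R^2$ with $u(0)=0$. Then
${\cal X}(u,A)\ge E_1-\pi$. If equality holds, $(u,A)$ is gauge equivalent to a
$1$-vortex with a monotone profile.
\end{prp}

\begin{proof}
Let $\av{\cdot}$ denote the mean over $\theta$. By Lemma~\ref{reg},
$R=\av{|u|^2}$ satisfies the assumption of Lemma~\ref{adapt}. Take $f,\beta,\eta,h$
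from that lemma, and put $U=fe^{i\theta}$, $A_0=(1-\beta)d\theta$. By
Lemma~\ref{est}(i) and the definition of $E_1$,
\begin{equation}\label{ref}
{\cal X}(U,A_0)\ge E_1-\pi .
\end{equation}
We show in five steps that ${\cal X}(u,A)\ge{\cal X}(U,A_0)$.

\medskip
(I) {\it Equations for the quotient.} Write $u=Uw$ and
$A-A_0=a_t\,dt+a_\theta\,d\theta$, and put $D_t=\partial_t-ia_t$,
$D_\theta=\partial_\theta-ia_\theta$. Define
$$
b=B-h,\qquad v=|w|^2-1,\qquad j=\Im(\bar wD_\theta w).
$$
Then $[D_t,D_\theta]=-ir^2b$, $\nabla^A_tu=U(D_t+y)w$ and
$\nabla^A_\theta u=U(D_\theta+i\beta)w$. By \eqref{feq}, equations \eqref{GL} become
\begin{gather}
D_t^2w+2yD_tw+D_\theta^2w+2i\beta D_\theta w=\frac\lambda2r^2Fvw,\label{weq}\\
\partial_tB=-F(j+\beta v+\beta),\qquad
\partial_\theta B=F\Im(\bar wD_tw).\label{max}
\end{gather}
We shall use the following functions of $t$:
\begin{gather*}
T=\av{|D_tw|^2},\quad S=\av{|D_\theta w|^2},\quad V=\av{v^2},\quad
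N=\av{(B-\av B)^2},\\
M=\partial_t\av j+r^2\av b .
\end{gather*}
The commutation relation and integration by parts in $\theta$ give
\begin{equation}\label{M}
M=2\Im\av{\overline{D_tw}\,D_\theta w}-r^2\av{bv}.
\end{equation}
Wirtinger's inequality, \eqref{max} and $F|w|^2=|u|^2\le1$ give the first of the
inequalities
\begin{equation}\label{wirt}
N\le FT,\qquad\av j^2\le\frac RF\,S ,
\end{equation}
and the second is the Schwarz inequality.

Near the origin $u=c_1re^{i\theta}+c_2re^{-i\theta}+O(r^2)$, and this expansion may
be differentiated. Also $a_t,a_\theta\to0$, $f/r\to f_0>0$ and $y\to1$. So $w$ is
bounded there, and with $c=|c_2|^2/f_0^2$,
\begin{equation}\label{origin}
T\to0,\qquad N\to0,\qquad S\to4c,\qquad\av j\to-2c\qquad(t\to-\infty).
\end{equation}

\medskip
(II) {\it Splitting of the energy.} Let $\varepsilon_0,\mu_0$ be the densities of
$(U,A_0)$. Expanding the squares and using \eqref{feq} for the terms linear in $v$,
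we find
$$
r^2\av{\varepsilon-\varepsilon_0}=F(T+S)+r^2\av{b^2}+\frac\lambda4r^2F^2V
+2F\beta\av j+2r^2h\av b+\partial_t\big(Fy\av v\big).
$$
By \eqref{ad} and by $\mu=B+\curl J$, respectively,
\begin{align*}
2F\beta\av j+2r^2h\av b&=2\eta M+2r^2(h-\eta)\av b-2\partial_t\big(\eta\av j\big),\\
r^2\av{\mu-\mu_0}&=M+\partial_t\big((F-1)\av j+F\beta\av v\big).
\end{align*}
Hence $r^2\av{(\varepsilon-\mu)-(\varepsilon_0-\mu_0)}={\cal J}+\dot{\cal H}$, where
\begin{align}
{\cal J}&=F(T+S)+r^2\av{b^2}+\frac\lambda4r^2F^2V+(2\eta-1)M+2r^2(h-\eta)\av b,
\label{J}\\
{\cal H}&=F(y-\beta)\av v+(1-F-2\eta)\av j.\nonumber
\end{align}
As $t\to\infty$ we have $v\to0$ uniformly. Since
$\int\av{|\nabla^A_\theta u|^2}dt<\infty$ and $\beta\to0$, also $\av j\to0$ along a
sequence. Integrating up to the points of this sequence and using \eqref{origin}, we
obtain
\begin{equation}\label{split}
\frac1\pi\big[{\cal X}(u,A)-{\cal X}(U,A_0)\big]
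=\int_{-\infty}^\infty{\cal J}\,dt-2c\,(2\eta(0)-1).
\end{equation}

\medskip
(III) {\it The region $r>r_1$.} Here $h=\eta$, and $|2\eta-1|\le F$ by
Lemma~\ref{est}(ii). By \eqref{M},
$F|M|\le F(T+S)+r^2\av{b^2}+\frac14r^2F^2V$. Therefore
\begin{equation}\label{outer}
{\cal J}\ge\frac{\lambda-1}4r^2F^2V\ge0 .
\end{equation}

\medskip
(IV) {\it A Pohozaev identity.} Multiply \eqref{weq} by $2\overline{D_tw}$, take the
real part and average. The commutation relation and \eqref{M} give
\begin{align*}
2\Re\av{\overline{D_tw}\,D_\theta^2w}&=-\dot S-2r^2\av{bj},\\
4\beta\Re\av{i\,\overline{D_tw}\,D_\theta w}&=-2\beta\big(M+r^2\av{bv}\big).
\end{align*}
Since $b-\av b=B-\av B$, the first equation of \eqref{max} gives
$$
\av{b(j+\beta v)}=\av b\big(\av j+\beta\av v\big)-\frac{\dot N}{2F}.
$$
Altogether,
\begin{equation}\label{poh}
2\beta M=\dot T+4yT-\dot S+\frac{r^2}F\dot N-\frac\lambda4r^2F\dot V
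-2r^2\av b\big(\av j+\beta\av v\big).
\end{equation}

\medskip
(V) {\it The region $r<r_1$.} Here $(2\eta-1)M=Z\cdot2\beta M$, and we insert
\eqref{poh} into \eqref{J}. The definition of $h$ in \eqref{ad} says that
$h-\eta=Z\beta\av v$. So the two terms containing $\av b\av v$ cancel; this is the
reason for that definition. Using $\dot Z=-F+\xi Z$ and $\av{b^2}=\av b^2+N$, we get
${\cal J}={\cal J}_1+\dot{\cal H}_1$, where
\begin{align*}
{\cal H}_1&=Z\Big(T-S+\frac{r^2}FN-\frac\lambda4r^2FV\Big),\\
{\cal J}_1&=\big[\alpha_1FT+\alpha_2N\big]
+\big[\xi ZS+r^2\av b^2-2r^2Z\av b\av j\big]
+\frac\lambda4r^2FZ(2+2y+\xi)V .
\end{align*}
By Lemma~\ref{est}(iii) and \eqref{wirt}, the first bracket is at least
$(\alpha_1+\alpha_2)N\ge0$. By \eqref{Z} and \eqref{wirt},
$\xi ZS\ge\frac{r^2Z}{2\beta}S+r^2Z^2\av j^2$. Hence
\begin{equation}\label{inner}
{\cal J}_1\ge\frac{r^2Z}{2\beta}S+r^2\big(\av b-Z\av j\big)^2+\frac\lambda2r^2FZV\ge0 .
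\end{equation}
The function ${\cal H}_1$ vanishes at $t_1$. By \eqref{origin} it tends to
$-2c(2\eta(0)-1)$ as $t\to-\infty$. So \eqref{split} becomes
\begin{equation}\label{final}
\frac1\pi\big[{\cal X}(u,A)-{\cal X}(U,A_0)\big]
=\int_{-\infty}^{t_1}{\cal J}_1\,dt+\int_{t_1}^\infty{\cal J}\,dt\ge0 .
\end{equation}
This also holds when $r_1=0$, since then $\eta(0)=\frac12$. With \eqref{ref}, the
inequality is proved.

\medskip
Suppose that equality holds. Then $(U,A_0)$ is a $1$-vortex. By \eqref{outer} and
\eqref{inner}, $|w|=1$ everywhere and $S=0$ for $r<r_1$. It follows that $h=\eta$,
that $M=0$ by \eqref{M}, and that $c(2\eta(0)-1)=0$. Now \eqref{J} and \eqref{split}
give $T=S=0$. Thus $\nabla w=i(A-A_0)w$ off the origin, with $A-A_0$ locally bounded.
So $w=e^{i\chi}$ with $\chi$ locally Lipschitz on $\R^2$, and $A=A_0+\nabla\chi$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem 1.1]
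By Lemma~\ref{approx} it suffices to prove \eqref{main1} for an elementary
configuration $(u,A)$, equal to $(e^{in\theta},n\,d\theta)$ outside $D_L$. For large
$\ell$ consider the torus $\R^2/(\ell\mathbb Z)^2$. Glue the trivial line bundles over
$D_{L+1}$ and over the complement of $\overline{D_L}$ by $e^{in\theta}$. This gives a
bundle of degree $n$, in which $(u,A)$ defines a configuration with the same energy.

Let $(u_\ell,A_\ell)$ minimize the energy in this bundle. It exists by the direct
method in the Coulomb gauge, the harmonic part of the connection being kept bounded
by gauge transformations. Since $\mu$ has integral $2\pi n$ over the torus, the
minimizer satisfies
$$
\frac12\int(\varepsilon-\mu)\le E(u,A)-\pi n .
$$
The bundle is nontrivial, so $u_\ell$ has a zero. Translate it to the origin and lift
the solution to $\R^2$, in the gauge
$A_\ell(x)=(-x_2,x_1)\int_0^1sB_\ell(sx)\,ds$. By Lemma~\ref{reg}, a subsequence
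converges in $C^\infty_{\rm loc}$ as $\ell\to\infty$. The limit $(u_\infty,A_\infty)$
is a solution of finite energy with $u_\infty(0)=0$. Since $\varepsilon-\mu\ge0$,
Fatou's lemma and Proposition~\ref{key} give
$$
E(u,A)-\pi n\ge{\cal X}(u_\infty,A_\infty)\ge E_1-\pi .
$$
This is \eqref{main1}.

A configuration of degree one with energy $E_1$ is therefore a minimizer in its
class. Compactly supported variations preserve the degree, so it is a solution. It
has a zero, since its winding number at infinity is one. By Proposition~\ref{key} it
is equivalent to a $1$-vortex with a monotone profile, and this profile is unique by
Lemma~\ref{uniq}.
\end{proof}

\subsection{Proof of Theorem 1.2}

The inequality $E(u,A)\ge E_n$ follows from Lemmas~\ref{approx}, \ref{rearr}
and~\ref{relax}.

Suppose that equality holds. Then $(u,A)$ is a solution, and by Lemma~\ref{reg} we
may apply Lemma~\ref{rearr} to it. The resulting pair $(f,\beta)$ minimizes
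${\cal R}$. By Lemmas~\ref{relax} and~\ref{uniq} it is the unique monotone profile,
and $X>Y>0$ a.e. Moreover, all three inequalities in \eqref{chain} are equalities for
a.e.\ $s$.

The third equality gives $I=2\pi rf'$. So for $0<s<1$ the compactly supported function
$(s-|u|)_+$ has the same Dirichlet integral as its rearrangement $(s-f)_+$. The theorem
of Brothers and Ziemer \cite{BrZ88} states that such a function is a translate of its
rearrangement, provided that the gradient of the latter is nonzero a.e.\ on the set
where it lies strictly between zero and its maximum. This is the case here.
Letting $s\uparrow1$, we get $|u(x)|=f(|x|)$ after a translation.

The second equality gives $|\beta_0|=\beta>0$, and so $\beta_0=\beta$ by continuity.
The first says that $J$ is tangential, with constant tangential component, on almost
every level circle. Hence $J/|u|^2=\beta\,d\theta$. Off the origin we can write
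$u=fe^{in\theta+i\chi}$ with $\chi$ single-valued, and then
$A=(n-\beta)d\theta+d\chi$. As $n-\beta=O(r)$, the function $\chi$ is Lipschitz near the
origin. So $(u,A)$ is equivalent to the $n$-vortex with profile $(f,\beta)$. \qed

\subsection{Proof of Theorem 1.3}

For $\lambda=1$, \eqref{bog} gives $E\ge\pi n=E_n$. The other cases of minimality are
contained in Theorems~\ref{T1} and~\ref{T2}. If $\lambda>1$ and $n\ge2$, the Hessian
of $E$ at the $n$-vortex has a negative direction \cite{GS00}. By density it may be
taken with compact support. It then preserves the degree and lowers the energy. \qed

\section{Concluding Remarks}

1$^\circ$. Each method uses the sign of $\lambda-1$ in an essential way. In
Lemma~\ref{relax} it enters through \eqref{QS}, and it makes the relaxation invisible
at the minimizer. In Theorem~\ref{T1} it enters through Lemma~\ref{est}(ii),
through \eqref{outer}, and through the sign of the density \eqref{bog}.

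2$^\circ$. The identity \eqref{poh} is used only for $r<r_1\le\sqrt5-1$, whatever
$\lambda$ is. Outside this disc the comparison is algebraic, and no information on
the other zeros of $u$ is needed.

3$^\circ$. Two parts of the picture of Jaffe and Taubes are not proved here. For
$\lambda>1$ and $n\ge2$, the infimum of $E$ in degree $n$ is expected to equal $nE_1$
and not to be attained; \eqref{main1} is a weaker bound. Also, our theorems classify
minimizers, and do not exclude other stable solutions of higher energy.

\appendix
\section*{Appendix A}

We prove Lemma~\ref{adapt}. Put $\underline f=r(r^2+8/\lambda)^{-1/2}$ and
$C_0=\sup R/\underline f^2<\infty$. For $\kappa\ge1$, to be fixed, let ${\cal K}$ be the
set of locally Lipschitz functions $\beta\ge0$ on $[0,\infty)$ with $\beta(0)=1$ and
$0\le-\beta'\le2\kappa r$. It is convex, and compact for locally uniform convergence.
We define a map $\beta\mapsto f\mapsto\tilde\beta$ on ${\cal K}$.

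\medskip
{\it From $\beta$ to $f$.} With $\underline y=1-\underline f^2$ we have
$$
\frac{\partial_t^2\underline f}{\underline f}=1-(1-\underline y)(1+3\underline y),\qquad
\frac\lambda2r^2(1-\underline f^2)=4(1-\underline y).
$$
So $\underline f$ is a subsolution of \eqref{feq}, while $1$ is a supersolution.
Solving on compact intervals and passing to the limit, we find a solution with
$\underline f\le f\le1$. It is unique by Lemma~\ref{comp}(ii). Put
$\Lambda=2\kappa+\lambda/2$. By \eqref{feq} and $0\le y\le1$, we have
$-\dot y\le\Lambda r^2$, and so $1-y\le\Lambda r^2/2$. With $f_0=\lim_{r\to0}f/r$, this
gives $f_0re^{-\Lambda r^2/4}\le f\le f_0r$. Taking $r^2=1/\Lambda$ and using $f\le1$,
we find $f_0^2\le2\Lambda$. Hence
$$
F\le\min(1,2\Lambda r^2),\qquad
\gamma_0:=\int_0^2\frac Fr\,dr\le\frac12+\frac12\log(8\Lambda).
$$

{\it From $f$ to $\tilde\beta$.} The function
$$
H(r,\eta)=\min\big(\eta,\tfrac12\big)+\frac RF\big(\eta-\tfrac12\big)_+
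$$
is the right-hand side of the last equation in \eqref{ad}. It is uniformly Lipschitz
and nondecreasing in $\eta$, and has the sign of $\eta$. For $\gamma\in\R$ the problem
$$
\eta'=-\frac Fr\tilde\beta,\qquad\tilde\beta'=-rH(r,\eta),\qquad
\eta(0)=\gamma,\quad\tilde\beta(0)=1
$$
has a unique global solution. The quadrants $\{\eta<0<\tilde\beta\}$ and
$\{\tilde\beta<0<\eta\}$ are forward invariant. So the sets $\Gamma_-$ and $\Gamma_+$ of
those $\gamma$ for which the solution meets them, respectively, are open and disjoint.

Clearly $(-\infty,0]\subset\Gamma_-$. If $\gamma>\frac12+\gamma_0$, then
$\eta>\frac12$ and $\tilde\beta\le1-r^2/4$ as long as $r\le2$ and $\tilde\beta\ge0$.
Thus $\gamma\in\Gamma_+$. Hence some $\gamma\in(0,\frac12+\gamma_0]$ lies in neither
set. For such a $\gamma$ both functions stay positive, since they cannot vanish at the
same point. They decrease, and the equations show that both limits are zero.

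This $\gamma$ is unique. Indeed, for two initial values $\gamma_1<\gamma_2$, the
inequalities $\eta_1<\eta_2$ and $\tilde\beta_1\ge\tilde\beta_2$ persist, and
$\eta_2-\eta_1$ is nondecreasing. So $\eta_1$ and $\eta_2$ cannot both tend to zero.

\medskip
{\it The fixed point.} Along the solution just found,
$0\le H\le\frac12+C_0\gamma_0$. This is at most $2\kappa$ if $\kappa$ is large, since
$\gamma_0=O(\log\kappa)$. Then $\tilde\beta\in{\cal K}$.

Let $\beta_k\to\beta$ in ${\cal K}$. By the Arzel\`a--Ascoli theorem and uniqueness,
$f_k\to f$ locally uniformly. The coefficients $F_k/r$ and $R/F_k$ are uniformly
bounded and converge pointwise, and the initial values of $\eta_k$ are bounded. Every
limit point of $(\eta_k,\tilde\beta_k)$ is therefore a nonnegative solution of the
limiting problem, and equals $(\eta,\tilde\beta)$ by uniqueness. So the map is
continuous. By the Schauder--Tychonoff theorem it has a fixed point, which has all the
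properties stated in Lemma~\ref{adapt}. \qed

\end{document}
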